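\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}

\numberwithin{equation}{section}

\renewcommand{\setminus}{\smallsetminus}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\stack}{\mathcal{M}^{\mathrm{Kss}}}
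\newcommand{\modspace}{M^{\mathrm{Kps}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Pic}{Pic}

\title{A Belyi theorem for K-moduli of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which curves occur as irreducible components of K-moduli spaces of Fano varieties: up to birational equivalence, they are exactly the curves defined over a number field.

More generally, we prove that every quotient of a Teichm\"uller space of punctured surfaces by a congruence subgroup, and in particular every connected finite \'etale cover of $M_{0,n}$, is an open subscheme of a K-moduli space. It follows that every Jacobian and every elliptic surface with a section, defined over a number field, is birational to a component, and that every finitely generated group is a quotient of the fundamental group of a connected component.
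\end{abstract}

\maketitle

\section{Introduction}

This article concerns the global geometry of the moduli spaces of Fano varieties. We work over $\CC$.

\subsection{Components of dimension one}

For us a \emph{Fano variety} is a projective variety with klt singularities and ample anticanonical divisor. Once the dimension and the anticanonical volume are fixed, K-semistable Fano varieties form an Artin stack of finite type. It has a projective good moduli space, whose closed points are the K-polystable Fano varieties; see \cite{Xu} for this theory and its history. We write $\stack$ and $\modspace$ for the disjoint unions of these stacks and of these spaces, over all dimensions and volumes.

A basic problem is to decide which varieties occur, up to birational equivalence, as irreducible components of $\modspace$. There is an arithmetic restriction. K-stability is insensitive to the ground field \cite{Zh}, so $\modspace$ is defined over $\QQ$ (see \cite[\S2]{XZ}), and its irreducible components are defined over number fields.

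The components that have been described explicitly, such as those for del Pezzo surfaces \cite{OSS} and for cubic $3$-folds \cite{LX}, tend to be unirational. An important exception comes from moduli spaces of rank $2$ vector bundles with fixed determinant of odd degree on curves of genus $g \geq 3$. These are K-stable, by work of Keller for a general curve and of Cheltsov and Ross for every curve (see \cite{CR}), and they give components birational to $M_g$. Locally, $\modspace$ can be reducible or non-reduced \cite{KaP, PV}. However, we have not found in the literature a component with non-zero irregularity, nor in particular a non-rational component of dimension $1$.

We solve the problem for curves, by showing that the arithmetic restriction is the only one.

\begin{maintheorem} \label{thm:curves}
A smooth projective curve is birational to an irreducible component of $\modspace$ if and only if it can be defined over a number field.
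\end{maintheorem}

The closest precedents concern other moduli problems. Diaz, Donagi and Harbater \cite{DDH} realised every curve over $\Qbar$ birationally as a Hurwitz space, and Ellenberg and McReynolds \cite{EM} as a Teichm\"uller curve. Like these authors, we start from Belyi's theorem \cite{Be}. Our task is then to store a branched covering of curves in a K-stable Fano variety, without losing information and without creating additional moduli.

There is a consequence for entire connected components.

\begin{maintheorem} \label{thm:topology}
Every finitely generated group is a quotient of the fundamental group of a connected component of $\modspace$.
\end{maintheorem}

\subsection{Components of higher dimension}

Fix integers $g \geq 0$ and $n \geq 1$ with $2g-2+n>0$. Let $\pi$, $\cT_{g,n}$ and $\Mod_{g,n}$ be the fundamental group, the Teichm\"uller space and the mapping class group of an oriented surface of genus $g$ with $n$ punctures. Mapping classes preserve the orientation and may permute the punctures. For a characteristic subgroup $N \subseteq \pi$ of finite index, put
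\[
\Mod_{g,n}[N] := \ker \big( \Mod_{g,n} \to \Out(\pi/N) \big).
\]
A subgroup $\Lambda \subseteq \Mod_{g,n}$ is a \emph{congruence subgroup} if it contains some $\Mod_{g,n}[N]$. In this case $\cT_{g,n}/\Lambda$ is a normal quasi-projective variety of dimension $3g-3+n$. The two theorems above are deduced from the following one.

\begin{maintheorem} \label{thm:teichmuller}
For every congruence subgroup $\Lambda \subseteq \Mod_{g,n}$ there is an open immersion
\[
\cT_{g,n}/\Lambda \hookrightarrow \modspace .
\]
Its image parametrises K-stable Fano varieties with terminal quotient singularities. If $g=0$, this holds for every subgroup $\Lambda$ of finite index. In particular, every connected finite \'etale cover of $M_{0,n}$ is an open subscheme of $\modspace$.
\end{maintheorem}

We comment on the statement and on its limits.
\begin{itemize}
\item The Fano varieties are explicit. They are finite quotients of the product of a moduli space of rank $2$ bundles on a curve with a power of the quintic del Pezzo surface (Construction~\ref{constr:fano}). The first factor records a Galois covering. The second factor has no moduli, and serves to record a finite set on which the Galois group acts.
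\item These Fano varieties are singular, and their dimension depends on $\Lambda$. We do not know whether Theorem~\ref{thm:curves} holds for smooth Fano varieties, or for Fano varieties of a fixed dimension.
\item The closure of the image is a generically reduced irreducible component of $\modspace$. We do not describe its boundary.
\end{itemize}

Whether every variety over $\Qbar$ is birational to a component of $\modspace$ remains open. Theorem~\ref{thm:teichmuller} gives a positive answer for several classical families.

\begin{maintheorem} \label{thm:examples}
Each of the following varieties is birational to an irreducible component of $\modspace$:
\begin{enumerate}[label=(\alph*)]
\item a quotient $(B_1 \times \cdots \times B_k)/A$, where the $B_i$ are smooth projective curves over $\Qbar$ and $A \subseteq \prod_i \Aut_{\Qbar}(B_i)$ is a finite group;
\item an abelian variety isogenous to a product of Jacobians of curves over $\Qbar$;
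\item an elliptic surface with a section, defined over $\Qbar$;
\item a Fermat hypersurface of any degree and any positive dimension.
\end{enumerate}
\end{maintheorem}

For instance, (b) covers all abelian surfaces and abelian $3$-folds over $\Qbar$, and (c) covers all K3 surfaces over $\Qbar$ which admit an elliptic fibration with a section.

\subsection*{Outline}
In \S\ref{sec:deformations} we give a criterion for a map to $\modspace$ to be an open immersion, and we study finite quotients of Fano manifolds. In \S\ref{sec:groups} we express a congruence subgroup as the stabiliser of a finite $\pi$-set. The Fano varieties are built in \S\ref{sec:fano}, which ends with the proof of Theorem~\ref{thm:teichmuller}. Theorems~\ref{thm:curves}, \ref{thm:topology} and \ref{thm:examples} are proved in \S\ref{sec:components}.

\subsection*{Notation and conventions}
Varieties are irreducible, and those defined over $\Qbar$ are regarded as complex varieties. Fundamental groups refer to the Euclidean topology. The tangent sheaf of a smooth variety $Y$ is $T_Y$, and $\frakS_n$ is the symmetric group. The space of first order deformations of a variety $X$ is $\mathbb{T}^1_X$.

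\section{Deformations and finite quotients} \label{sec:deformations}

\subsection{Open subschemes of K-moduli}

Let $X$ be a K-stable Fano variety, and let $R$ be the hull of its $\QQ$-Gorenstein deformation functor. The group $\Aut(X)$ is finite, and the completed local ring of $\modspace$ at $[X]$ is $R^{\Aut(X)}$; see \cite{Xu, AHR}. The embedding dimension of $R$ is at most $\dim \mathbb{T}^1_X$.

\begin{lemma} \label{lem:open}
Let $U$ be a normal variety of dimension $d$, and let $\iota \colon U \to \modspace$ be a morphism which is injective on closed points. Suppose that every Fano variety $X$ in the image is K-stable and satisfies $\dim \mathbb{T}^1_X \leq d$. Then $\iota$ is an open immersion.
\end{lemma}

\begin{proof}
Take $[X]$ in the image and let $R$ be as above. Since $\iota$ is injective, $\dim R = \dim_{[X]} \modspace \geq d$. The embedding dimension of $R$ is at most $d$, so $R$ is regular of dimension $d$. Hence $\modspace$ is normal of dimension $d$ at $[X]$.

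Thus $\iota$ factors through a connected component $U'$ of the normal locus of $\modspace$, and $U'$ is a normal variety of dimension $d$. The injective morphism $U \to U'$ is dominant, hence birational because the characteristic is $0$. It is an open immersion by Zariski's main theorem.
\end{proof}

\subsection{Quotients of Fano manifolds}

The next proposition collects standard facts. The argument for (2) goes back to Schlessinger \cite{Sch}.

\begin{proposition} \label{prop:quotients}
Let $Y$ be a smooth Fano variety, and let $\Gamma \subseteq \Aut(Y)$ be a finite group acting freely outside a closed subset of codimension $\geq 3$. Then $X = Y/\Gamma$ is a Fano variety with the following properties.
\begin{enumerate}
\item If $Y$ has a K\"ahler--Einstein metric and $\rH^0(Y,T_Y)=0$, then $X$ is K-stable.
\item $\dim \mathbb{T}^1_X \leq \dim \rH^1(Y,T_Y)^\Gamma$.
\item If $X'=Y'/\Gamma'$ is another such quotient, then every isomorphism $X \to X'$ lifts to an isomorphism $Y \to Y'$ which conjugates $\Gamma$ to $\Gamma'$.
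\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y^\circ \subseteq Y$ be the locus where the action is free, and let $X^\circ = Y^\circ/\Gamma$. The variety $X$ has quotient singularities and $K_X$ pulls back to $K_Y$, so $X$ is Fano. No stabiliser contains a reflection, so $X^\circ$ is the smooth locus of $X$.

(1) The K\"ahler--Einstein metric in the class $c_1(Y)$ is unique \cite{BM}, hence $\Gamma$-invariant. It descends to an orbifold K\"ahler--Einstein metric on $X$, so $X$ is K-polystable \cite{Ber}. A vector field on $X^\circ$ lifts to $Y^\circ$ and extends to $Y$, hence it vanishes. Therefore $\Aut(X)$ is finite and $X$ is K-stable.

(2) Let $j \colon X^\circ \to X$ be the inclusion, and let $\mathcal{X}$ be a first order deformation of $X$. The sheaf $\mathcal{O}_{\mathcal{X}}$ is an extension of $\mathcal{O}_X$ by $\mathcal{O}_X$, and $\mathcal{O}_X = j_* \mathcal{O}_{X^\circ}$ by normality. Hence $\mathcal{O}_{\mathcal{X}} = j_* (\mathcal{O}_{\mathcal{X}} \vert_{X^\circ})$. So $\mathbb{T}^1_X$ injects into
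\[
\rH^1(X^\circ, T_{X^\circ}) = \rH^1(Y^\circ, T_{Y^\circ})^\Gamma = \rH^1(Y,T_Y)^\Gamma .
\]
The last equality holds because $Y \setminus Y^\circ$ has codimension $\geq 3$.

(3) Smooth Fano varieties are simply connected, hence so is $Y^\circ$. Thus $Y^\circ$ is the universal cover of the smooth locus of $X$, with deck group $\Gamma$, and $Y$ is the normalisation of $X$ in the function field of $Y^\circ$. The assertion follows.
\end{proof}

\section{Group-theoretic interlude} \label{sec:groups}

\subsection{Subgroups of free groups}

We need a subgroup of a free group which is preserved by very few automorphisms. We cut it out using homology modulo several auxiliary primes, a device which also appears in \cite{EM}.

\begin{lemma} \label{lem:free}
Let $\pi$ be a free group of finite rank $r \geq 2$, and let $N \subseteq \pi$ be a characteristic subgroup of finite index. There is a subgroup $H \subseteq N$ of finite index such that every automorphism $\alpha$ of $\pi$ with $\alpha(H)=H$ induces the identity on $\pi/N$.
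\end{lemma}

\begin{proof}
Put $Q = \pi/N$. By Dirichlet's theorem we can choose distinct primes $\ell_q \equiv 1 \pmod{\vert Q \vert}$, one for each $q \in Q$. Write $k_q = \FF_{\ell_q}$. The group $Q$ acts by conjugation on $V_q := \rH_1(N,k_q)$. The chain complex of the $Q$-cover of a wedge of $r$ circles gives an exact sequence
\[
0 \to V_q \to k_q[Q]^{\oplus r} \to k_q[Q] \to k_q \to 0 .
\]
By Maschke's theorem, $V_q$ contains a copy of the regular representation $k_q[Q]$.

Let $m_q$ be the order of $q$, let $\zeta_q \in k_q$ be a primitive $m_q$th root of unity, and let $W_q \subseteq V_q$ be the $\zeta_q$-eigenspace of $q$. It contains the element
\[
e_q = \sum_{i=0}^{m_q-1} \zeta_q^{-i} q^i \in k_q[Q].
\]
The stabiliser of $e_q$ in $Q$ is trivial. Indeed, an element fixing $e_q$ preserves its support $\langle q \rangle$, so it is a power $q^i$, and $q^i e_q = \zeta_q^i e_q$.

The homomorphism $N \to \prod_q V_q$ is surjective because the primes are distinct. Let $H$ be the preimage of $\prod_q W_q$. Suppose that $\alpha(H)=H$, and let $\bar\alpha$ be the induced automorphism of $Q$. Then $\alpha$ acts on each $V_q$ and preserves $W_q$, which is the image of $H$. We have $\alpha(q v) = \bar\alpha(q) \alpha(v)$ for $v \in V_q$, so $\bar\alpha(q)$ acts on $W_q$ as the scalar $\zeta_q$. In particular $\bar\alpha(q) e_q = q e_q$, whence $\bar\alpha(q)=q$.
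\end{proof}

\subsection{From congruence subgroups to finite sets}

From now on $\pi$ is the fundamental group of the surface of genus $g$ with $n$ punctures. It is free of rank $2g+n-1 \geq 2$. Through $\Out(\pi)$, the group $\Mod_{g,n}$ acts on the isomorphism classes of finite $\pi$-sets.

\begin{proposition} \label{prop:set}
Let $\Lambda \subseteq \Mod_{g,n}$ be a congruence subgroup. There is a finite $\pi$-set $\Omega$ with the following properties, where $G$ is the image of $\pi$ in the permutation group of $\Omega$.
\begin{enumerate}
\item The stabiliser in $\Mod_{g,n}$ of the isomorphism class of $\Omega$ is $\Lambda$.
\item $\vert G \vert \geq 24$, and a simple loop around any puncture has order $\geq 4$ in $G$.
\item Every non-trivial element of $G$ has at least two cycles of length $\geq 2$ on $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $N$ with $\Mod_{g,n}[N] \subseteq \Lambda$. Since $\pi$ is finitely generated and residually finite, we may shrink $N$ so that $\vert \pi/N \vert \geq 24$ and the loops around the punctures have order $\geq 4$ in $\pi/N$. Take $H \subseteq N$ as in Lemma~\ref{lem:free}. A mapping class which fixes the class $[\pi/H]$ is represented by an automorphism of $\pi$ preserving $H$. So it lies in $\Mod_{g,n}[N]$, and hence in $\Lambda$.

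The $\Lambda$-orbit $O$ of $[\pi/H]$ is finite, because $\pi$ has finitely many subgroups of each index. Let $\Omega$ be the disjoint union of two copies of each member of $O$. Then (3) is clear, and (2) holds because $G$ surjects onto $\pi/N$.

The class of $\Omega$ is fixed by $\Lambda$. Conversely, a mapping class $\varphi$ which fixes it must preserve $O$. So $\varphi [\pi/H] = \lambda [\pi/H]$ for some $\lambda \in \Lambda$. By the first paragraph $\lambda^{-1}\varphi \in \Lambda$, which proves (1).
\end{proof}

In genus $0$ the congruence condition is automatic.

\begin{theorem}[Diaz--Donagi--Harbater \cite{DDH}, Asada \cite{As}, Thurston \cite{McR}] \label{thm:csp}
Every subgroup of finite index of $\Mod_{0,n}$ is a congruence subgroup.
\end{theorem}

This is usually stated for the pure mapping class group. The version above follows, because $\Mod_{0,n}[N]$ fixes every puncture as soon as $N$ lies in the kernel of $\pi \to \rH_1(\pi, \ZZ/3\ZZ)$.

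\section{Fano varieties attached to coverings} \label{sec:fano}

\subsection{From finite sets to curves}

\begin{definition} \label{def:triple}
A \emph{triple} $(C,G,\Omega)$ consists of a smooth projective curve $C$ of genus $\geq 4$, a subgroup $G \subseteq \Aut(C)$, and a finite $G$-set $\Omega$ on which every non-trivial element of $G$ has at least two cycles of length $\geq 2$.

An \emph{isomorphism} $(C,G,\Omega) \to (C',G',\Omega')$ consists of an isomorphism $C \to C'$ which conjugates $G$ to $G'$, and a bijection $\Omega \to \Omega'$ which is equivariant for the resulting isomorphism $G \to G'$.
\end{definition}

\begin{construction} \label{constr:triple}
Let $\Lambda$, $\Omega$ and $G$ be as in Proposition~\ref{prop:set}. A point $\tau \in \cT_{g,n}$ gives a curve $D_\tau$ of genus $g$, a set $P_\tau \subset D_\tau$ of $n$ points, and an identification of $\pi_1(D_\tau \setminus P_\tau)$ with $\pi$ up to conjugation. Let $C_\tau \to D_\tau$ be the connected Galois covering defined by $\pi \to G$.

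Its branch locus is exactly $P_\tau$, and the ramification indices $e_1, \dots, e_n$ are $\geq 4$. So the genus $h$ of $C_\tau$ satisfies
\[
2h-2 = \vert G \vert \Big( 2g-2+\sum_{i=1}^n \big(1-\tfrac{1}{e_i}\big) \Big) \geq \frac{\vert G \vert}{4} \geq 6 .
\]
Thus $(C_\tau, G, \Omega)$ is a triple.
\end{construction}

\begin{lemma} \label{lem:triples}
In the setting of Construction~\ref{constr:triple}:
\begin{enumerate}
\item the triples attached to $\tau$ and $\tau'$ are isomorphic if and only if $\tau' \in \Lambda \tau$;
\item $\dim \rH^1(C_\tau, T_{C_\tau})^G = 3g-3+n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The triple determines the disconnected covering
\[
(C_\tau \times \Omega)/G \longrightarrow C_\tau/G = D_\tau ,
\]
whose branch locus is $P_\tau$ and whose monodromy is the $\pi$-set $\Omega$. Conversely, this covering determines the triple up to isomorphism: since $G$ is faithful on $\Omega$, the curve $C_\tau$ is its Galois closure.

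So the two triples are isomorphic if and only if there is an isomorphism $(D_\tau,P_\tau) \to (D_{\tau'},P_{\tau'})$ whose mapping class fixes the class of $\Omega$. By Proposition~\ref{prop:set}(1), this says that an element of $\Lambda$ sends $\tau$ to $\tau'$.

(2) The space is dual to the space of $G$-invariant quadratic differentials on $C_\tau$. These are the pullbacks of the sections of $\mathcal{O}_{D_\tau}(2K_{D_\tau}+P_\tau)$, and we conclude by Riemann--Roch.
\end{proof}

\subsection{Moduli of rank $2$ bundles}

Let $C$ be a smooth projective curve of genus $h \geq 4$. We denote by $\SU_C$ the moduli space of stable rank $2$ bundles on $C$ with a fixed determinant of odd degree. Up to isomorphism it does not depend on the determinant. It is a smooth Fano variety of dimension $3h-3$ and Picard rank $1$. We use the following known results.

\begin{theorem} \label{thm:bundles}
Let $C$ and $C'$ be smooth projective curves of genus $\geq 4$.
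\begin{enumerate}
\item \textup{(Cheltsov--Ross \cite[Theorem~1.1]{CR})} The variety $\SU_C$ is K-stable.
\item \textup{(\cite{MN, KoP}, see also \cite{BGM})} Every isomorphism $\SU_C \to \SU_{C'}$ has the form $E \mapsto \sigma_* E \otimes \xi$, for a unique isomorphism $\sigma \colon C \to C'$ and a line bundle $\xi$ on $C'$. This gives an exact sequence
\[
1 \to \Pic(C)[2] \to \Aut(\SU_C) \to \Aut(C) \to 1 .
\]
\item \textup{(\cite{NR1})} We have $\rH^0(\SU_C,T_{\SU_C})=0$, and the Kodaira--Spencer map
\[
\rH^1(C,T_C) \to \rH^1(\SU_C,T_{\SU_C})
\]
is an isomorphism.
\item \textup{(\cite{NR2})} The fixed locus in $\SU_C$ of a non-trivial element of $\Pic(C)[2]$ has dimension $h-1$.
\end{enumerate}
\end{theorem}

Dualisation does not appear in (2) because in rank $2$ it is a twist by a line bundle. The map in (3) is equivariant with respect to $\Aut(\SU_C) \to \Aut(C)$. Indeed, forming the relative moduli space commutes with isomorphisms of families of curves and with twists, and line bundles and their square roots lift to first order deformations of $C$.

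\subsection{From curves to Fano varieties}

Let $S$ be the smooth del Pezzo surface of degree $5$. It satisfies $\rH^0(S,T_S)=\rH^1(S,T_S)=0$, and it has a K\"ahler--Einstein metric \cite{Ti1}.

\begin{construction} \label{constr:fano}
Let $(C,G,\Omega)$ be a triple, and let $\Gamma \subseteq \Aut(\SU_C)$ be the preimage of $G$. The finite group $\Gamma$ acts on $S^\Omega$ through $G$, by permuting the factors. We set
\[
Y := \SU_C \times S^\Omega \qquad \text{and} \qquad X(C,G,\Omega) := Y/\Gamma ,
\]
where $\Gamma$ acts diagonally.
\end{construction}

\begin{proposition} \label{prop:fano}
The group $\Gamma$ acts freely on $Y$ outside a closed subset of codimension $\geq 4$. The quotient $X = X(C,G,\Omega)$ is a K-stable Fano variety with terminal quotient singularities, and
\[
\dim \mathbb{T}^1_X \leq \dim \rH^1(C,T_C)^G .
\]
\end{proposition}

\begin{proof}
Let $1 \neq \gamma \in \Gamma$. If $\gamma \in \Pic(C)[2]$, then by Theorem~\ref{thm:bundles}(4) it is an involution whose fixed locus has codimension $2h-2 \geq 6$. Its age at a fixed point is $h-1 \geq 3$.

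Otherwise $\gamma$ has at least two cycles of length $\geq 2$ on $\Omega$. At a fixed point, a cycle of length $m$ contributes every $m$th root of unity twice to the eigenvalues of $\gamma$ on the tangent space. So it contributes $2(m-1)$ to the codimension of the fixed locus and $m-1$ to the age. Hence the codimension is $\geq 4$ and the age is $\geq 2$.

This proves the first assertion, and $X$ is terminal by the Reid--Tai criterion \cite{Re}.

By Theorem~\ref{thm:bundles}(1) and \cite{CDS, Ti2}, the manifold $\SU_C$ has a K\"ahler--Einstein metric, hence so does $Y$. The structure sheaves of the factors of $Y$ have no higher cohomology. So the K\"unneth formula and Theorem~\ref{thm:bundles}(3) give $\rH^0(Y,T_Y)=0$ and
\[
\rH^1(Y,T_Y)^\Gamma = \rH^1(\SU_C,T_{\SU_C})^\Gamma = \rH^1(C,T_C)^G .
\]
Now apply Proposition~\ref{prop:quotients}.
\end{proof}

Next we show that the Fano variety remembers the whole triple.

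\begin{proposition} \label{prop:torelli}
The varieties $X(C,G,\Omega)$ and $X(C',G',\Omega')$ are isomorphic if and only if the triples $(C,G,\Omega)$ and $(C',G',\Omega')$ are isomorphic.
\end{proposition}

\begin{proof}
Isomorphic triples clearly give isomorphic varieties. Conversely, if the varieties are isomorphic, then Proposition~\ref{prop:quotients}(3) gives an isomorphism
\[
u \colon Y = \SU_C \times S^\Omega \longrightarrow Y' = \SU_{C'} \times S^{\Omega'}
\]
which conjugates $\Gamma$ to $\Gamma'$. We claim that $u$ respects the product decompositions.

By a contraction we mean a surjective morphism with connected fibres onto a normal projective variety. The Picard group of $Y$ is the direct sum of those of its factors. So every semiample line bundle on $Y$ is an exterior product of semiample line bundles, and every contraction of $Y$ is a product of contractions of the factors. Neither $\SU_{C'}$ nor $S$ is a product of two varieties of positive dimension. Hence the composite of $u$ with the projection onto a factor of $Y'$ is a projection of $Y$ followed by a contraction of that single factor.

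Since $\SU_C$ has Picard rank $1$, each of its non-constant contractions is an isomorphism. A contraction $S \to S$ is birational and preserves the Picard rank, so it is an isomorphism too. As $\SU_C$ and $\SU_{C'}$ have dimension $>2$, we conclude that $u$ is the product of an isomorphism $f \colon \SU_C \to \SU_{C'}$ and of isomorphisms between the copies of $S$, which are matched by a bijection $b \colon \Omega \to \Omega'$. This proves the claim.

Let $\sigma \colon C \to C'$ be the isomorphism attached to $f$ by Theorem~\ref{thm:bundles}(2). Take $\gamma \in \Gamma$ and put $\gamma' = u \gamma u^{-1} \in \Gamma'$. Let $\bar\gamma \in G$ and $\bar\gamma' \in G'$ be their images. On the first factor we have $\gamma' = f \gamma f^{-1}$, hence $\bar\gamma' = \sigma \bar\gamma \sigma^{-1}$. Looking at how the other factors are permuted, we find $\bar\gamma' \circ b = b \circ \bar\gamma$. So $(\sigma,b)$ is an isomorphism of triples.
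\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:teichmuller}]
Let $\Lambda$ be a congruence subgroup, and put $U = \cT_{g,n}/\Lambda$. Take $\Omega$ and $G$ as in Proposition~\ref{prop:set}, and set $X_\tau := X(C_\tau,G,\Omega)$. By Proposition~\ref{prop:fano} and Lemma~\ref{lem:triples}(2), $X_\tau$ is a K-stable Fano variety with terminal quotient singularities, and
\[
\dim \mathbb{T}^1_{X_\tau} \leq 3g-3+n = \dim U .
\]
By Lemma~\ref{lem:triples}(1) and Proposition~\ref{prop:torelli}, the rule $\tau \mapsto [X_\tau]$ gives a well defined injective map $\iota \colon U(\CC) \to \modspace(\CC)$.

We check that $\iota$ is a morphism. Choose a torsion-free normal subgroup $\Lambda' \subseteq \Lambda$ of finite index. The smooth variety $U' = \cT_{g,n}/\Lambda'$ carries a universal family of pairs $(D_\tau,P_\tau)$. A covering of one fibre, branched along the marked points, extends over an \'etale neighbourhood in the base. So there are a surjective \'etale morphism $V \to U'$ and a smooth family of curves $\mathcal{C} \to V$ with a $G$-action, whose fibres give the triples of Construction~\ref{constr:triple}.

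After refining $V$, we may assume that $\mathcal{C} \to V$ has a section. This gives a line bundle of relative degree $1$, and a smooth projective family $\mathcal{S} \to V$ of moduli spaces of rank $2$ bundles. The groups $\Gamma$ of Construction~\ref{constr:fano} form a finite \'etale group scheme over $V$, an extension of $G$ by the $2$-torsion of the relative Jacobian. After a further refinement it is constant. Put
\[
\mathcal{Y} = \mathcal{S} \times S^\Omega \qquad \text{and} \qquad \mathcal{X} = \mathcal{Y}/\Gamma .
\]
Taking $\Gamma$-invariants is exact and commutes with base change. Hence $\mathcal{X} \to V$ is flat, with fibres the varieties $X_\tau$. For the same reason, each reflexive power $\omega_{\mathcal{X}/V}^{[m]}$, being the invariant direct image of $\omega_{\mathcal{Y}/V}^{\otimes m}$, is flat and commutes with base change. We obtain a morphism $V \to \stack \to \modspace$, which on closed points is $\iota$ composed with $V \to U$. It descends to $U'$, because $V \times_{U'} V$ is reduced and $\modspace$ is separated. It then descends to the quotient $U$ of $U'$ by the finite group $\Lambda/\Lambda'$.

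By Lemma~\ref{lem:open}, $\iota$ is an open immersion. The statement for $g=0$ follows from Theorem~\ref{thm:csp}. Finally, the connected finite \'etale covers of $M_{0,n}$ are the quotients of $\cT_{0,n}$ by the subgroups of finite index of the pure mapping class group.
\end{proof}

\begin{example}
Let $(g,n)=(1,1)$, so that $\Mod_{1,1} = \mathrm{SL}_2(\ZZ)$ and $\cT_{1,1}$ is the upper half plane. If $N$ is the kernel of $\pi \to \rH_1(\pi,\ZZ/m\ZZ)$, then $\Mod_{1,1}[N]$ is the principal congruence subgroup of level $m$. So every open modular curve is an open subscheme of $\modspace$. For $m=7$ we get an irreducible component whose normalisation is the Klein quartic.
\end{example}

\section{Components of K-moduli} \label{sec:components}

\subsection{Curves}

We use Belyi's theorem \cite{Be} in the following form. Given a smooth projective curve $B$ over $\Qbar$ and a finite set $\Sigma \subset B(\Qbar)$, there is a finite morphism $\beta \colon B \to \PP^1$ which is \'etale over $\PP^1 \setminus \{0,1,\infty\}$ and maps $\Sigma$ into $\{0,1,\infty\}$. We call $\beta$ a \emph{Belyi map}.

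\begin{proof}[Proof of Theorem~\ref{thm:curves}]
As recalled in the introduction, the irreducible components of $\modspace$ are defined over number fields, and hence so are their normalisations.

Conversely, let $B$ be defined over a number field. A Belyi map exhibits a dense open subset $B^\circ \subset B$ as a finite \'etale cover of $\PP^1 \setminus \{0,1,\infty\} = M_{0,4}$. By Theorem~\ref{thm:teichmuller}, $B^\circ$ is an open subscheme of $\modspace$. Its closure is an irreducible component birational to $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:topology}]
Let $B$ be a smooth projective curve of genus $k$ over $\Qbar$. Embed $B^\circ$ in $\modspace$ as above, and let $M$ be the connected component containing it. Since $M$ is projective, the embedding extends to a morphism $\nu \colon B \to M$, and $\nu^{-1}(B^\circ)=B^\circ$.

Choose a closed disc $\Delta \subset B$ whose interior contains the finite set $B \setminus B^\circ$, and let $c \colon B \to B/\Delta$ be the map collapsing it to a point. Define $\rho \colon M \to B/\Delta$ to be $c$ on $B^\circ$, and to be the point $c(\Delta)$ outside the compact subset $\overline{B \setminus \Delta}$ of $B^\circ$. These two open sets cover $M$, and the definitions agree on their intersection, so $\rho$ is continuous.

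The composite $\rho \circ \nu = c$ is a homotopy equivalence. Hence $\pi_1(M)$ surjects onto $\pi_1(B)$, which surjects onto the free group of rank $k$. As $k$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Varieties of higher dimension}

\begin{lemma} \label{lem:sandwich}
Let $V$ be a variety and let $W \to M_{0,n}$ be a connected finite \'etale cover. Suppose that the map $W \to M_{0,n}/\frakS_n$ is a composite of dominant rational maps
\[
W \dashrightarrow V \dashrightarrow M_{0,n}/\frakS_n .
\]
Then $V$ is birational to an irreducible component of $\modspace$.
\end{lemma}

\begin{proof}
After passing to a further cover, we may assume that $W = \cT_{0,n}/\Lambda'$ with $\Lambda'$ normal in $\Mod_{0,n}$. The extension of function fields given by $W \to M_{0,n}/\frakS_n$ is then Galois, and its group is a quotient of $\Mod_{0,n}/\Lambda'$. So $V$ is birational to $\cT_{0,n}/\Lambda$ for a subgroup $\Lambda \supseteq \Lambda'$, and Theorem~\ref{thm:teichmuller} applies.
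\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
We verify the hypothesis of Lemma~\ref{lem:sandwich} in each case. We view $M_{0,k+3}$ as the complement of the diagonals in $(\PP^1 \setminus \{0,1,\infty\})^k$.

(a) Let $A_i$ be the image of $A$ in $\Aut(B_i)$. Choose a Belyi map on $B_i/A_i$ which sends the branch points of $B_i \to B_i/A_i$ into $\{0,1,\infty\}$. The resulting finite morphism $\prod_i B_i \to (\PP^1)^k$ is \'etale over $M_{0,k+3}$, and it factors through the quotient by $A$.

(b) Let $V \to J := \prod_i \mathrm{Jac}(B_i)$ be an isogeny, let $g_i$ be the genus of $B_i$, and put $k = \sum_i g_i$. Belyi maps on the curves $B_i$ exhibit a dense open subset $W_0 \subset \prod_i B_i^{g_i}$ as a finite \'etale cover of $M_{0,k+3}$. The Abel--Jacobi map identifies $J$ birationally with $\prod_i (B_i^{g_i}/\frakS_{g_i})$, so $W_0 \to M_{0,k+3}/\frakS_{k+3}$ factors rationally through $J$. Take for $W$ a connected component of $W_0 \times_J V$.

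(c) Let $V \to B$ be the elliptic surface. If its $j$-invariant is constant, then it is birational to a surface of type (a). Assume that the $j$-invariant is not constant. After a finite base change $B' \to B$ defined over $\Qbar$, the generic fibre has an equation
\[
y^2 = x(x-1)(x-\lambda),
\]
where $\lambda$ is a non-constant rational function on $B'$. After translating by a point of order $2$, we may assume that the origin is $(\lambda,0)$. The points of order $2$ then lie over $x=0,1,\infty$.

Let $V'$ be the normalisation of $\PP^1 \times \PP^1$, with coordinates $(\lambda,x)$, in the function field of $V \times_B B'$. Let $\Sigma \subset \PP^1(\Qbar)$ consist of $0$, $1$, $\infty$ and the branch values of $\lambda \colon B' \to \PP^1$. Then $V' \to \PP^1 \times \PP^1$ is \'etale over the locus where $\lambda \notin \Sigma$, $x \notin \Sigma$ and $x \neq \lambda$.

Let $\frakS_3$ act on $\PP^1$ by the M\"obius transformations permuting $0,1,\infty$. The orbit of $(\lambda,x)$ under the diagonal action depends only on the elliptic curve and on the point of it. So $V' \to (\PP^1 \times \PP^1)/\frakS_3$ factors rationally through $V$. Applying Belyi's theorem to $\PP^1/\frakS_3$, we find an $\frakS_3$-invariant Belyi map $\beta \colon \PP^1 \to \PP^1$ with $\beta(\Sigma) \subseteq \{0,1,\infty\}$. The finite morphism
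\[
(\beta(\lambda), \beta(x)) \colon V' \longrightarrow \PP^1 \times \PP^1
\]
is \'etale over $M_{0,5}$ and factors rationally through $V$.

(d) Let $V$ be the Fermat hypersurface of degree $m$ and dimension $k$. Raising the coordinates to the $m$th power gives a finite morphism from $V$ to the hyperplane $\{u_0 + \cdots + u_{k+1}=0\}$, which is \'etale where all the $u_i$ are non-zero. Write $u_i = t_i - t_{i+1}$, with indices modulo $k+2$. This identifies $M_{0,k+3}$, the space of $k+2$ distinct points $t_i \in \CC$ up to affine transformations, with an open subset of this locus. Take for $W$ its preimage in $V$.
\end{proof}

\end{document}
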